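# Proof of the two freezing transitions in the density of states of 2D Dirac Hamiltonians with gauge, scalar and mass disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two dimensional Dirac fermions in a random vector potential of arbitrary strength $\sigma>0$, with a random scalar potential of small variance $\delta$ and a random mass of variance at most $\delta$. We prove that the density of states near zero energy is finite, nonzero, and pointwise equal to $\delta^{\alpha+o(1)}$, with $\alpha=(2-z)/z'$. The dynamical exponent $z$ freezes at $\sigma=2$ and the crossover exponent $z'$ freezes at $\sigma=1/2$. We also prove that the number of states per unit area in $[-E,E]$ is $E\,(E+\delta^{z/z'})^{2/z-1+o(1)}$, uniformly down to $\delta=0$. Horovitz and Le Doussal predicted these exponents, for the model without random mass, from a replica variational calculation. The proof bounds the Born series around the random gauge model to all orders and combines this with spectral averaging on the high points of the zero energy wave function.

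## I. Introduction

Ludwig, Fisher, Shankar and Grinstein [1] proposed Dirac fermions with a random vector potential, scalar potential and mass as a model of the integer quantum Hall (QH) plateau transition. With the vector potential alone the model has a line of fixed points, on which the density of states (DOS) behaves as $|E|^{2/z-1}$. The other two kinds of disorder drive it from this line to strong coupling (see [2] for a review).

On the fixed line, Ref. [1] found $z=1+\sigma$. The exact zero energy state was later seen to freeze at $\sigma=2$ [3]. Horovitz and Le Doussal [4] predicted that $z$ freezes there too, as did Motrunich, Damle and Huse [5]. Renormalization group calculations [6] reproduce this, and the strong disorder regime has been studied numerically [7].

Ref. [4] also treated a weak scalar potential. It predicted a finite DOS $\rho(0)\sim\delta^\alpha$, with a second transition at $\sigma=1/2$ related to directed polymers with random signs [8]. We know of no proof of this prediction.

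Rigorous methods give upper bounds on the DOS of random Schrödinger operators [9,10], and also lower bounds [9,11]. For Dirac operators there are regularity results in a spectral gap [12] and exact results in one dimension [13]. None of these determines an anomalous exponent of the present kind. Here Wegner's argument gives only $\rho\lesssim\delta^{-1/2}$.

In this paper we prove matching upper and lower bounds for every $\sigma>0$, and we allow a random mass as well. There are three difficulties.

- For $\sigma<2$ the energies of interest are much smaller than the size $\sqrt\delta$ of the potential, so perturbation theory in operator norm fails.
- As $\sigma\to0$, more and more orders of the Born series are relevant by power counting.
- A pointwise bound on the DOS involves arbitrarily long distances, where the system is strongly coupled.

Section II defines the model and states the theorem. Section III shows that, below the crossover length, every solution follows the zero energy states of the pure gauge model. Section IV deduces the theorem by arguments that hold whatever happens at larger distances. We borrow the scale by scale control of a truncated expansion from rigorous renormalization group methods [14], thick points from multiplicative chaos [15], and spectral averaging from [9–11].

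## II. Model, definitions, and exact mappings

### A. The Hamiltonian and its density of states

On $L^2(\mathbb R^2;\mathbb C^2)$, with Pauli matrices $\tau_1,\tau_2,\tau_3$, let
$$H=\boldsymbol\tau\cdot(-i\nabla-\mathbf A)+W+m\tau_3,\qquad \mathbf A=(\partial_2V,-\partial_1V).\tag{1}$$
The field $V$ is centered Gaussian, with stationary increments and spectral density $\pi\sigma|\hat q(k)|^2/|k|^2$. The cutoff $q$ is smooth and radial, has integral one, and is supported in $|x|\le1/4$. Then $U=2V$ satisfies $\mathbb E(U(x)-U(0))^2=4\sigma\ln|x|+O(1)$ at large $|x|$, as in [4].

A *cell* is a unit square centered at a point $x\in\mathbb Z^2$, and $1_x$ is its indicator. Let $w,w'$ be constant on cells, with independent standard Gaussian values, independent of $V$. We take
$$W=\sqrt\delta\,w,\qquad m=\sqrt{\delta'}\,w',\qquad 0\le\delta'\le\delta .$$
We write $\mathbb E_w$ for the average over these potentials at fixed $U$. With $\Pi_I$ the spectral projector of $H$, the DOS measure is $\nu(I)=\mathbb E\operatorname{Tr}(1_x\Pi_I1_x)$.

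Define
$$z=\begin{cases}1+\sigma,&\sigma\le2,\\ \sqrt{8\sigma}-1,&\sigma\ge2,\end{cases}\qquad
z'=\begin{cases}4\sigma,&\sigma\le1/2,\\ 2(\sqrt{8\sigma}-1),&\sigma\ge1/2,\end{cases}\tag{2}$$
and put $\alpha=(2-z)/z'$ and $E_\delta=\delta^{z/z'}$.

**Theorem.** *Fix $\sigma>0$. The following hold uniformly in $\delta'\in[0,\delta]$.*

*(a) For $\delta>0$ the measure $\nu$ has a locally bounded density $\rho$. For every $\kappa>0$ and all small enough $\delta$,*
$$\delta^{\alpha+\kappa}\le\rho(E)\le\delta^{\alpha-\kappa}\qquad\text{for almost every }|E|\le\delta^\kappa E_\delta .\tag{3}$$
*The upper bound holds for almost every $|E|\le E_\delta$.*

*(b) For $E>0$ and $\delta\ge0$, as $E+E_\delta\to0$,*
$$\nu([-E,E])=E\,(E+E_\delta)^{2/z-1+o(1)}.\tag{4}$$

We use three standard facts.

**(F1)** The potentials are locally bounded, so $H$ is essentially self-adjoint on $C_c^\infty$. Moreover $\nu$ is finite on bounded sets. Indeed, let $R=(H-i)^{-1}$ and take smooth cutoffs with $\chi_1\chi_2=\chi_1$. By ellipticity, a cutoff times $R$ lies in the Schatten class $S_4$, with norm controlled linearly by the local size of the potentials. Hence $\chi_1R^2=\chi_1R\chi_2R+\chi_1R[H,\chi_2]R^2$ is Hilbert–Schmidt, and its norm has all moments.

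**(F2)** Let $X,Y$ be bounded operators that act on the restriction of a spinor to a bounded set. Suppose $\|X\psi\|\le\|Y\psi\|$ for all $H^1_{\rm loc}$ solutions of $H\psi=E\psi$ with $E$ in a bounded interval $I$. Then $\operatorname{Tr}Xg(H)X^*\le\operatorname{Tr}Yg(H)Y^*$ for bounded $g\ge0$ supported in $I$. This follows from (F1) and the expansion in generalized eigenfunctions [16].

**(F3)** For bounded $\phi\ge0$, spectral averaging [10] gives
$$\int\langle\phi^{1/2}v,\Pi_I(H+t\phi)\phi^{1/2}v\rangle\,dt\le|I|\,\|v\|^2.$$
Let $u$ be supported on a union $S$ of cells, with $u$ and $S$ depending on $U$ only. Averaging over the component of $w$ along $1_S$ gives
$$\mathbb E_w\langle u,\Pi_Iu\rangle\le|I|\,\delta^{-1/2}|S|^{1/2}\|u\|^2.\tag{5}$$

### B. Mapping to the free Dirac operator

Let $H_0=-i\boldsymbol\tau\cdot\nabla$. The first term of (1) equals $e^{-\tau_3V}H_0e^{-\tau_3V}$. Put $\psi=e^{\tau_3V}f$ and $\xi=e^{\tau_3V}\Phi$. For a scalar function $J$, the equation $(H-E)\psi=J\xi$ becomes
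$$H_0f=-\varrho,\qquad \varrho=Pf-P'\Phi,\qquad P=(W+m\tau_3-E)e^{\tau_3U},\qquad P'=Je^{\tau_3U}.\tag{6}$$

Fix a smooth radial $\chi$ with $0\le\chi\le1$, equal to one for $|x|\le1/2$ and zero for $|x|\ge1$. The truncated propagator
$$G_r(x)=\chi(x/r)\,\frac{i\boldsymbol\tau\cdot x}{2\pi|x|^2}$$
is odd and off-diagonal. It satisfies $G_r*H_0f=f-\theta_r*f$, where $\theta_r=r^{-2}\theta_1(\cdot/r)$ is a smooth radial scalar of integral one, supported in $|x|\le r$. Thus
$$f=\theta_r*f-G_r*\varrho.\tag{7}$$
We also fix a smooth even $\vartheta\ge0$, supported in the unit disc, whose $\mathbb Z^2$ translates sum to one.

### C. Decomposition of the gauge field

Let $\tilde q=q/\|q\|_2$. Since $\int_0^\infty|\hat{\tilde q}(sk)|^2s\,ds=2\pi/|k|^2$, we can split $U$ into pieces $U_{r,R}$ with covariance
$$2\sigma\;q*q*\int_r^R(\tilde q*\tilde q)(\cdot/s)\,\frac{ds}{s}.$$
Pieces with disjoint ranges of $s$ are independent. Write $U_R=U_{0,R}$ and $U_{r,\infty}=U-U_r$. The last field, like $U$, is defined up to an additive constant.

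For $1\le r\le R<\infty$, the fields $U_R$ and $U_{r,R}$ are smooth, stationary, and have range of dependence $R$. The covariance of $U_{r,R}$ is $2\sigma\ln^+\frac{R}{r+|x|}+O(1)$, with gradient $O(1/r)$. The supremum of $r|\nabla U_{r,R}|$ over a ball of radius $O(r)$ has Gaussian tails, uniformly in $r\ge1$ and $R\le\infty$.

Kahane's moment theorem and convexity inequality [15] give, for $t\ge1$ and $\sigma\beta^2t<2$,
$$\Big\|\sum_{y\in r\mathbb Z^2,\;|y|\le O(R)}e^{\beta U_{r,R}(y)}\Big\|_{L^t}\lesssim(R/r)^{2+\sigma\beta^2}.\tag{8}$$
If $\sigma\beta^2t=2$ and $t>1$, interpolation with a crude bound on a higher moment gives (8) with an arbitrarily small loss in the exponent.

## III. Perturbations of the random vector potential model

Let $\beta_c=\sqrt{2/\sigma}$ and $\zeta(p)=2/p+\sigma p-1$. For $b=1,2$ put
$$p_b=\max\Big(\frac{2}{b\sigma},\beta_c\Big),\qquad z_b=\zeta(p_b)=\zeta(\min(b,\beta_c)).$$
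Then $z_1=z$, $z_2=z'/2$, $0\le z_1-z_2\le1$ and $\sigma p_b\ge1$. At length $L$ the effective couplings of the energy and of the potentials will be
$$\lambda_E=|E|L^{z_1},\qquad\lambda_W=\sqrt\delta\,L^{z_2}.$$

### A. Born series to all orders

Call a Hilbert space valued function *admissible at scale $R$* if its norm is at most $1$ and its Lipschitz constant is at most $1/R$. A *chain* of length $k$ at a dyadic scale $R\ge1$ is
$$I_R=\int\bigotimes_{j=1}^k\Big[\varphi_j(x_j)\,v_j(x_j)\,e^{s_jU_R(x_j)}\Big]\prod_{j<k}G_R(x_j-x_{j+1})\;dx_1\cdots dx_k .$$
Here each edge $G_R$ stands for one of its two nonzero entries, and the signs $s_j=\pm1$ alternate. The $\varphi_j$ are deterministic and admissible, and $\varphi_1$ is supported in a ball of radius $R$.

A vertex has type $b_j=1$ if $v_j=1$. It has type $b_j=2$ if $v_j$ is $w$, $w'$ or a third independent copy $w''$. Set
$$\frac1p=\sum_j\frac1{p_{b_j}},\qquad d=\sum_jz_{b_j}=\frac2p+\sum_j(\sigma p_{b_j}-1).$$
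The terms of the last sum are nonnegative and $p\le p_{b_j}$. Therefore
$$d\ge2/p,\qquad d\ge\zeta(p).\tag{9}$$
Write $\|X\|_w=(\mathbb E_w\|X\|^2)^{1/2}$, where the average includes $w''$, and $|||X|||=(\mathbb E\|X\|_w^p)^{1/p}$. The exponent $p$ decreases with the order. This is how we accommodate the heavy tails of $e^{U}$.

**Lemma 1.** *For every $k$ and $\kappa>0$, $\;|||I_R|||\le C_{k,\kappa}R^{1+d+\kappa}$.*

*Proof.* We use induction on $k$. The arbitrarily small number $\kappa$ may change from line to line.

*Step 1: the longest edge.* Write each edge as $G_1+\sum_r(G_{2r}-G_r)$ and sort by the longest edge. This splits $I_R$ into $O(\ln2R)$ terms. In one of them all edges are $G_1$, and we assign it the scale $r=1$. In each of the others, for some dyadic $r<R$, a nonempty set of edges are $G_{2r}-G_r$ and the rest are $G_r$.

Fix a term, put $K=R/r$, and insert $\sum_{y\in r\mathbb Z^2}\vartheta((x_1-y)/r)$. The term becomes a sum over $O(K^2)$ points,
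$$\sum_ye^{sU_{r,R}(y)}X_y,\qquad s=\sum_js_j\in\{0,\pm1\}.\tag{10}$$
The localized term $X_y$ involves a ball of radius $O(r)$. It contains the field $U_r$ and the test functions $\varphi_je^{s_jh_y}$, where $h_y=U_{r,R}-U_{r,R}(y)$.

With any deterministic test functions admissible at scale $r$ on that ball, a localized term satisfies
$$|||X_y|||\lesssim r^{1+d+\kappa}.\tag{11}$$
For the term with all edges $G_1$, this follows by taking absolute values.

For the other terms, Fourier transformation writes each long edge as $r^{-1}$ times a bounded pairing of an admissible function of $x_j$ with one of $x_{j+1}$. Cutting the long edges leaves shorter chains at scale $r$, after $O(1)$ further localizations. All moments of a Gaussian polynomial of bounded degree are comparable, by hypercontractivity [17]. So $\|\cdot\|_w$ of the product is at most a constant times the product of the norms $\|\cdot\|_w$. Hölder's inequality in $U$ and the induction hypothesis give (11), because $1/p$ and $d$ are additive.

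We apply (11) conditionally on $U_{r,R}$. The actual test functions then cost a factor
$$\Xi=\max_y\exp O\Big(1+r\sup_{B(y,O(r))}|\nabla U_{r,R}|\Big).$$
All moments of $\Xi$ are polynomial in $K$, and $\Xi\lesssim K^\kappa$ outside an event whose probability decays faster than any power of $K$. By Hölder's inequality that event is negligible below. It remains to show that the sum (10) costs at most $K^{1+d+\kappa}$ relative to (11).

*Step 2: summation.* Suppose the chain has a vertex of type $b$, so that $p\le p_b$. We claim that
$$\Big\|\Big(\sum_y\big(e^{sU_{r,R}(y)}\|X_y\|_w\big)^b\Big)^{1/b}\Big\|_{L^p}\lesssim R^{1+d+\kappa}.\tag{12}$$
If $p\le b$, subadditivity of the power $p/b$ gives the cost $(K^{2+\sigma p^2})^{1/p}=K^{1+\zeta(p)}$, which suffices by (9).

If $p>b$, then $b<\beta_c$ and $\sigma bp\le2$. Use Minkowski's inequality in $L^{p/b}$ conditionally on $U_{r,R}$, and then (8) with $\beta=b$. The cost is $K^{2/b+\sigma b+\kappa}=K^{1+z_b+\kappa}$. This proves (12).

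If some vertex has type 1, the triangle inequality and (12) with $b=1$ finish the proof. Suppose all vertices have type 2. At fixed $U$, the variables $X_y-\mathbb E_wX_y$ are independent beyond distance $O(r)$, so (12) with $b=2$ bounds their contribution.

*Step 3: the means.* For odd $k$, $\mathbb E_wX_y=0$. For even $k$ we have $s=0$. If $p\le2$, direct summation costs $K^{2\max(1,1/p)}\le K^{1+d}$, by (9).

Let $p>2$. Replacing the $\varphi_j$ by the constants $\varphi_j(y)$ makes an error of relative size $1/K$ in each term, for a total cost $K$. After this replacement, let $Z_y^\ell$ be $\mathbb E_wX_y$ with $h_y$ replaced by $U_{r,\ell}-U_{r,\ell}(y)$, for dyadic $r\le\ell\le R$.

The reflection $x\mapsto2y-x$ preserves the laws of all fields and reverses the sign of each of the $k-1$ edges. As $k-1$ is odd, $\mathbb EZ_y^\ell=0$. By (11), multilinearity and the gradient bound for $U_{\ell,2\ell}$,
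$$\|Z_y^{2\ell}-Z_y^\ell\|_{L^p}\lesssim(r/\ell)\,r^{1+d+\kappa}.$$
These differences are centered and have range of dependence $O(\ell)$. Group them in squares of side $\ell$. The Marcinkiewicz–Zygmund inequality bounds the cost of their sum by $(R/\ell)(\ell/r)^2(r/\ell)=K$. The sum of the $Z_y^r$ likewise costs $K$. Telescoping over $\ell$ completes the proof. ∎

### B. Finite size regime

Fix $\epsilon>0$, small depending on $\sigma$, and put
$$n=\lceil\epsilon^{-7}\rceil,\qquad N=\lceil\epsilon^{-8}\rceil,\qquad D=\epsilon^{-5}.$$
Let $M$ be a large power of two, and set
$$r_i=M^i\ \ (0\le i\le n),\qquad L=r_n,\qquad\lambda=L^{-\epsilon^2},\qquad T=L^{\epsilon^3}.$$
From now on $C,c>0$ depend on $\sigma$ only. Constants implicit in $\lesssim$ and $O(\cdot)$ may depend on $\epsilon$. They, and factors $L^{o(1)}$, are smaller than $T$ for large $L$. Note that $M\le T$ and $T^C\lambda^{1/4}\to0$.

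We always assume $\lambda_E,\lambda_W\le\lambda$, and $E$ may be complex. Let $\Lambda$ be the union of the cells centered in $[-L^2,L^2]^2$. All local estimates are made within distance $L^{3/2}$ of the origin. Put
$$U^{(j)}=U_{r_{j-1},r_j},\qquad\omega_i(x)=\exp\sum_{j=1}^i|U^{(j)}(x)|.$$

A *probe* of level $i\ge1$, type $b$ and sign $s$ is a nonempty union $S$ of cells on which
$$\omega_i\le T^Ce^{sU_{r_i}},\qquad|S|^{1/b}e^{sU_{r_i}}\ge T^{-C}r_i^{1+z_b}.\tag{13}$$
With $e_\pm$ the eigenvectors of $\tau_3$, we associate to it the vector
$$u_S=|S|^{-1}1_S\,e^{-sU_{r_i}/2}e_s,\qquad\|u_S\|^2\le T^C|S|^{1/b-1}r_i^{-1-z_b}.\tag{14}$$

**Lemma 2.** *There is an event $\mathcal R$, depending on $U$ only, with $\mathbb P(\mathcal R^c)\le L^{-c/\epsilon}$, on which the following hold in $\Lambda$.*

1. *$|U_1|$, $|\nabla U_1|$, $r_i|\nabla U_{r_i,\infty}|$ and $r_{j-1}|\nabla U^{(j)}|$ are at most $(\ln L)^{2/3}$, and $e^{|U^{(j)}|}\le T$.*
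2. *Each ball $B(y,r_{i-1})\subset\Lambda$ with $y\in r_{i-1}\mathbb Z^2$ contains a probe of level $i$ of each type and sign.*

*Proof.* The first statement is a union bound on Gaussian tails. For its last part, $U^{(j)}$ has variance $(2\sigma/n)\ln L+O(1)$, and $n\epsilon^6\ge1/\epsilon$.

For $i\le2$ any single cell is now a probe. Let $i\ge3$ and, by symmetry, $s=+$. Put $r=r_{i-2}$ and $\beta=(1-\epsilon^3)\min(b,\beta_c)$. In a square of side $r$, let $S$ consist of the cells whose centers satisfy
$$|U^{(j)}(x)-2\sigma\beta\ln M|\le\epsilon^3\ln M\qquad(1\le j\le i-2).$$
Let $Z$ be the sum of $e^{\beta U_{1,r}(x)}$ over the centers in the square, and let $Z'$ be the sum over $S$. Gaussian tilting shows that $\mathbb EZ'\sim\mathbb EZ\asymp r^{2+\sigma\beta^2}$. By (8) with some $t>1$ and the Paley–Zygmund inequality, $Z'\ge\mathbb EZ/2$ with probability bounded below independently of $L$.

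The ball contains $\gtrsim M^2$ independent such squares. So one of them succeeds, except with probability exponentially small in $M^2$. For that square,
$$|S|\ge T^{-C}r^{2-\sigma\beta^2},\qquad e^{U_{r_i}}\ge T^{-C}r^{2\sigma\beta}\ \text{ on }S,$$
and $U^{(j)}\ge0$ on $S$ for $j\le i-2$. Finally, $(2-\sigma\beta^2)/b+2\sigma\beta$ equals $1+z_b$ at $\beta=\min(b,\beta_c)$. This gives (13). ∎

On $\mathcal R$ we select one probe for each such ball, level, type and sign, as a function of $U$. Only these are used below. Note also that $\omega_i$ and $e^{|U_{r_i}|}$ are at most $T^{n+1}\le L^{D/2}$.

A *block* is a pair $(i,y)$ with $y\in r_i\mathbb Z^2$. Its *local gauge* is the choice of additive constant for which $U_{r_i,\infty}(y)=0$. With $r=r_i$, consider in this gauge all chains of length $k\le N$ at scale $r$ with test functions $e^{s_jU_{r,\infty}}$. Multiply the first test function by $\chi((x-y)/6r)$. Tensor the first and the last with
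$$\mathbf e(x)=(1+|\mathbf k|)^{-3}e^{i\mathbf k\cdot x/r}\in L^2(d^2\mathbf k).$$
The block is *good* if all these chains satisfy $\|I_r\|_w\le rL^dT^{k/2}$. This property depends on $U$ only.

Apply Lemma 1 conditionally on $U_{r,\infty}$, and then Markov's inequality. Since $dp\ge2$ and $kp\ge p_2$,
$$\mathbb P\big((i,y)\text{ is not good}\big)\le(r_i/L)^2\,T^{-p_2/3}.\tag{15}$$
On $\mathcal R$ all blocks of levels $0$ and $1$ are good, because their chains are trivially at most $T^{Ck}\le L^d$.

For a smooth spinor let $\|\Psi\|_r=\max_{|\mu|\le3}r^{|\mu|}\sup|\partial^\mu\Psi|$, with the supremum over $B(y,(N+4)r)$.

**Lemma 3.** *Let $\phi\ge0$ be constant on cells, depend on $U$ only, and satisfy $\|\phi\|_2=1$. Write $w=w^\perp+t\phi$ with $t=\langle\phi,w\rangle$. Let $J$ be $\sqrt\delta\,\phi$ or $\lambda L^{-z}$. At fixed $U$ there is an event $\mathcal W$, independent of $t$, whose complement has probability smaller than any power of $L$, with the following property.*

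*For all $|t|\le\ln L$ we have $|w|,|w'|\le2\ln L$ in $\Lambda$, and in the local gauge of every good block,*
$$|\langle\varphi,(PG_r)^{k-1}\tilde P\,\Psi\rangle|\le r(T\lambda)^k\|\varphi\|_r\|\Psi\|_r\qquad(k\le N,\ \tilde P\in\{P,P'\}),\tag{16}$$
*for all smooth $\Psi$ and all smooth $\varphi$ supported in $B(y,3r)$. For $k=1$, the $E$ term and the $W,m$ terms of $P$ obey this bound separately, with $\lambda$ replaced by $\lambda_E$ and $\lambda_W$ respectively.*

*Proof.* A chain with $\phi$ at its last vertex is the $w''$ average of $\langle\phi,w''\rangle$ times the chain with $w''$ there. So it obeys the same bound in $\|\cdot\|_w$.

Expand each chain in Hermite polynomials of $t$. The coefficients are Gaussian polynomials in $(w^\perp,w')$ with no larger norm. By hypercontractivity and a union bound, outside an event of the stated probability all chains of good blocks have norm at most $rL^dT^{3k/4}$ for all $|t|\le\ln L$.

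After a cutoff, $\varphi$ and $\Psi$ are pairings of $\mathbf e(x)$ with vectors of norms $O(\|\varphi\|_r)$ and $O(\|\Psi\|_r)$. A vertex of type $b$ carries a coefficient at most $\lambda L^{-z_b}$. Summing over vertex types gives (16). The bound on $w,w'$ is a Gaussian union bound. ∎

### C. Relation to the zero energy states

This subsection is deterministic. We work on $\mathcal R\cap\mathcal W\cap\{|t|\le\ln L\}$. Let $\psi\in H^1_{\rm loc}$ solve $(H-E)\psi=J\xi$, with $\Phi$ smooth and compactly supported, possibly zero.

Put $F_i=\theta_{r_i}*f$ and $\Gamma_i=\exp(\tau_3U_{r_i,\infty}/2)$, and define
$$[\Psi]_i(x)=\max_{|\mu|\le3}r_i^{|\mu|}|\Gamma_i(x)\partial^\mu\Psi(x)|,\qquad a_i(x)=\sup_{B(x,2Nr_i)}\big([F_i]_i+[\Phi]_i\big).$$
The amplitude $a_i$ does not depend on the additive constant in $U$. Passing to the local gauge of $(i,y)$ multiplies $f$ and $\Phi$ by $\Gamma_i(y)$, and $\varrho$ by $\Gamma_i(y)^{-1}$. Over distances $O(r_i)$, the entries of $\Gamma_i$ change by factors $L^{o(1)}$.

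Negligible errors are measured by
$$\mathcal N=L^{-D}\big(\|\psi\|_{L^2(\Lambda)}+\|\xi\|_\infty\big).$$
In a local gauge of level zero we have $|P|,|P'|\le\lambda$ near the block. Since $G_1\in L^{4/3}$, two applications of (7) give $|\psi|\le TL^D\mathcal N$. Hence, near any block and in its local gauge,
$$|f|+[F_i]_i\le L^{3D}\mathcal N.\tag{17}$$

**Lemma 4.** *Let $(i,y)$ be good, $r=r_i$ and $|x-y|\le r$. Let $\varphi$ be supported in $B(y,3r)$ with $\|\varphi\|_r\le1$. In the local gauge,*
$$|\langle\varphi,P(f-F_i)\rangle|\le rT^C(\lambda^2a_i(x)+\mathcal N),\qquad|\langle\varphi,\varrho\rangle|\le rT^C(\lambda a_i(x)+\mathcal N).\tag{18}$$

*Proof.* Iterating (7) gives
$$f=\sum_{k=0}^{N-2}(-G_rP)^k(F_i+G_rP'\Phi)+(-G_rP)^{N-1}f.\tag{19}$$
In $\langle\varphi,P(f-F_i)\rangle$, the sum produces chains of length at least two, which (16) bounds.

For the remainder let $\mathcal L_k(\Psi)=\langle\varphi,(PG_r)^{k-1}P\Psi\rangle$, viewed as a functional on $L^\infty$. Then $\mathcal L_{k+1}(\Psi)=\mathcal L_k(G_rP\Psi)$. Split $G_r=G_s+(G_r-G_s)$ with $s=L^{-2D}$. Since $|P|\le L^D$,
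$$\|G_sP\Psi\|_\infty\le\lambda\|\Psi\|_\infty,\qquad\|(G_r-G_s)P\Psi\|_r\le L^{10D}\|\Psi\|_\infty .$$
By (16), $\|\mathcal L_{k+1}\|\le\lambda\|\mathcal L_k\|+L^{11D}(T\lambda)^k$. Therefore $\|\mathcal L_N\|\le NL^{11D}(T\lambda)^{N-1}\le L^{-3D}$, and (17) bounds the remainder by $\mathcal N$.

The second inequality follows by adding (16) with $k=1$. ∎

Call $x$ *$i$-good* if all blocks $(j,y)$ with $j\le i$ and $|y-x|\le N'r_i$ are good. Here $N'$ depends on $\epsilon$ only, and is large enough to contain the $O(r_i)$ neighborhoods in the next proof.

**Lemma 5.** *Let $x$ be $i$-good, with $i\ge1$. At $x$, and at all points within distance $r_i$ of it,*
$$|\psi|\le T^C\omega_i^{1/2}(a_i+\mathcal N),\tag{20}$$
$$a_i\le T^C\Big(\max_S|\langle u_S,\psi\rangle|+\sup_{B(x,N'r_i)}[\Phi]_i+\mathcal N\Big).\tag{21}$$
*The maximum is over the probes of level $i$ in $B(x,N'r_i)$, of both signs and of either one fixed type.*

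*Proof.* By (7), $F_{j-1}-F_j=(G_{r_{j-1}}-G_{r_j})*\varrho$ for $1\le j\le i$. For $|\mu|\le3$, the function $r_{j-1}^{|\mu|}\partial^\mu(G_{r_{j-1}}-G_{r_j})$ has norm $\|\cdot\|_{r_j}\lesssim M^4/r_j$. So (18) gives, on $B(x,2Nr_{j-1})$,
$$r_{j-1}^{|\mu|}\,|\Gamma_j\partial^\mu(F_{j-1}-F_j)|\le T^C(\lambda a_j(x)+\mathcal N).\tag{22}$$
For $\mu=0$ this also holds with $j=0$ and $F_{-1}=f$, at the point $x$. To see this, bound (19) at $r=1$ in supremum norm.

Since $\Gamma_{j-1}=e^{\tau_3U^{(j)}/2}\Gamma_j$, (22) implies
$$a_{j-1}(x)\le L^{o(1)}e^{|U^{(j)}(x)|/2}\big(a_j(x)+T^C\mathcal N\big).$$
There are boundedly many levels, so $\omega_j^{1/2}a_j\le L^{o(1)}\omega_i^{1/2}(a_i+T^C\mathcal N)$ for $j\le i$. Now use
$$\psi-e^{\tau_3V}F_i=\sum_{j=0}^ie^{\tau_3U_{r_j}/2}\,\Gamma_j(F_{j-1}-F_j).$$
Together with (22), this gives
$$|\psi-e^{\tau_3V}F_i|\le T^C\omega_i^{1/2}(\lambda a_i+\mathcal N).\tag{23}$$
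The same argument applies at every point within $O(r_i)$ of $x$. This proves (20).

On a probe of sign $s$, the first condition in (13) and (23) show that $\langle u_S,\psi\rangle$ equals the average over $S$ of $(\Gamma_iF_i)_s$, up to an error $T^C(\lambda\sup_Sa_i+\mathcal N)$. Every point has probes of both signs within distance $2r_{i-1}$. Over that distance $\Gamma_iF_i$ changes by at most $L^{o(1)}M^{-1}a_i$. This bounds $|\Gamma_iF_i|$.

Its derivatives are controlled by (18) and the identity
$$F_i=\theta_{r_i}*F_i-(G_{r_i}*\theta_{r_i})*\varrho.$$
As $T^C\lambda\le M^{-1}$, we obtain at every point $x'$ within $O(r_i)$ of $x$
$$[F_i]_i(x')\le T^C\big(\max_S|\langle u_S,\psi\rangle|+\mathcal N\big)+M^{-1/2}\sup_{B(x',3Nr_i)}\big([F_i]_i+[\Phi]_i\big).$$
Iterate this $\lceil6nD\rceil$ times and end with (17). This proves (21). ∎

## IV. Full quantum Hall problem

### A. Upper bound on the DOS

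Let $I$ be an interval in $I_0=[-\lambda L^{-z},\lambda L^{-z}]$. Put $\mathfrak c_1=1$ and, if $\delta>0$, $\mathfrak c_2=|I|\delta^{-1/2}$. We show that
$$\nu(I)\le T^C\,\mathfrak c_b\,L^{z-z_b-2}\qquad(b=1,2).\tag{24}$$
Fix a cell $x$ and apply Lemma 3 with $\phi=1_x$, so that $t=w(x)$. Let $\mathcal G=\mathcal R\cap\mathcal W\cap\{|t|\le\ln L\}$.

*Exceptional samples.* Let $\pi_k$ project onto spinors that are constant on the $k^2$ equal subsquares of the cell. For a solution of $H\psi=E\psi$ with bounded $E$, the Poincaré inequality and the interior $H^1$ estimate give
$$\|1_x\psi\|^2\le\|\pi_k\psi\|^2+\tfrac1{36}\sum_{|x'-x|_\infty\le1}\|1_{x'}\psi\|^2.\tag{25}$$
This holds once $k$ exceeds a constant times one plus the local supremum of the potentials. For $|t|\in[l,l+1]$, with $l$ an integer, we can take $k=k_0(1+l)$, where $k_0$ is independent of $t$ and has all moments.

Apply (F2). The last term contributes at most $\nu(I)/4$. For the first term, use $\operatorname{Tr}\pi_k=2k^2$ if $b=1$, and (F3) on each interval of $t$ if $b=2$. Since $\mathcal R\cap\mathcal W$ is independent of $t$, the Cauchy–Schwarz inequality gives
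$$\mathbb E\big[1_{\mathcal G^c}\operatorname{Tr}(1_x\Pi_I1_x)\big]\le\mathfrak c_bL^{-c/\epsilon}+\nu(I)/4.\tag{26}$$
Without the indicator, the same argument gives $\nu(I)\le O(|I|)$ for any fixed $\delta>0$ on any bounded range of energies. So $\nu$ has a locally bounded density.

*Regular samples.* Let $\iota(x)$ be the largest $i\le n$ for which $x$ is $i$-good. On $\mathcal R$ it is at least $1$. By (5) and (14), a probe of level $j$ and type $b$ satisfies
$$\mathbb E_w\langle u_S,\Pi_Iu_S\rangle\le T^C\mathfrak c_b\,r_j^{-1-z_b}.$$
For $1\le j\le\iota(x)$, Lemma 5 with $\Phi=0$ gives, on $\mathcal G$,
$$\|1_x\psi\|^2\le T^C\omega_j(x)\sum_S|\langle u_S,\psi\rangle|^2+L^{-D}\|\psi\|_{L^2(\Lambda)}^2 .$$
The sum has $O(M^2)$ terms. Choose the best $j$, which depends on $U$ only. By (F2) and (26), after absorbing the multiples of $\nu(I)$,
$$\nu(I)\le T^C\mathfrak c_b\Big(\mathbb E\big[1_{\mathcal R}Y_{\iota(x)}(x)\big]+L^{-c/\epsilon}\Big),\qquad Y_i=\min_{0\le j\le i}\omega_jr_j^{-1-z_b}.\tag{27}$$
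Including $j=0$ in the minimum costs at most a factor $T$, and it makes $Y_i\le1$.

*Average over the gauge field.* Let $\beta=\min(1,\beta_c)$. As $Y_j\le1$,
$$\mathbb EY_j\le\mathbb E\big(\omega_jr_j^{-1-z_b}\big)^\beta\lesssim r_j^{\sigma\beta^2-\beta(1+z_b)}=r_j^{z-z_b-2}.\tag{28}$$
Let $\Sigma_i$ be the sum of $Y_i(x)$ over the lattice points of a square of side $r_i$. Expand $\mathbb E\Sigma_i^k$ as a sum over $x_1,\dots,x_k$.

Let $j\le i$ be the largest level such that $x_k$ is farther than $r_j$ from all earlier points, with $j=0$ if there is none. Then $Y_i(x_k)\le Y_j(x_k)$, and $Y_j(x_k)$ is independent of the other factors. There are $O(M^2r_j^2)$ such points $x_k$. By (28), $z\ge z_b$ and induction on $k$,
$$\|\Sigma_i\|_{L^k}\lesssim M^2L^{z-z_b}\qquad\text{for every fixed }k.$$

If $\iota(x)=i<n$ for some $x$ in the square, there is a bad block of level at most $i+1$ within distance $O(r_{i+1})$. By (15) this has probability $O(M^2r_i^2/L^2)$. Hölder's inequality with large $k$ gives
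$$r_i^{-2}\,\mathbb E\sum_xY_i(x)1_{\{\iota(x)=i\}}\le T^CL^{z-z_b-2}.$$
For $i=n$ the same bound is immediate. Average (27) over $x\in[0,L)^2$ and sum over $i$. This proves (24).

### B. Lower bound on the DOS

Assume $\lambda/T\le\lambda_W\le\lambda$. We show that
$$\rho(E)\ge L^{z-2-C\epsilon}\qquad\text{for almost every }|E|\le\lambda^2L^{-z}.\tag{29}$$
The idea is to place a logarithmic peak in $U$, at a small cost in probability. A bounded shift of $w$ then moves spectral weight through $E$, whatever the surroundings are.

*A rare region.* Let $K=T^{c_0}$ with $c_0=\min(1,p_2/9)$, and put $K_1=K^{1/8}$. Define $\gamma=4/(c_0\epsilon)$, so that $K^{-\gamma/2}=\lambda^2$. Use the gauge $U_{L,\infty}(0)=0$ and write $h=U_{L,\infty}$.

Let $\mathcal A_1$ be the event that $\mathcal R$ holds, all blocks centered in $B(0,5KL)$ are good, and
$$T^{-C}\le e^{h(x)}(1+|x|/L)^\gamma\le T^C\qquad(|x|\le5KL).\tag{30}$$
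Tilt the law of $U$ by the normalized weight $\exp[\frac\gamma{2\sigma}U_{L,KL}(0)]$. This adds to $U_{L,KL}$ the function $\gamma\ln^+\frac{KL}{L+|x|}+O(1)$, whose gradient is $O(1/L)$. The proofs of Lemma 2 and of (15) are unaffected. The unshifted $h$ is at most $C\ln K$ in absolute value on the ball with high probability, and $K^2T^{-p_2/3}\to0$.

So $\mathcal A_1$ has tilted probability at least $1/2$. By the Cauchy–Schwarz inequality,
$$\mathbb P(\mathcal A_1)\gtrsim K^{-\gamma^2/2\sigma}\ge L^{-C\epsilon}.$$

On $\mathcal A_1$, let $\phi$ be the unit vector proportional to
$$\sum_S|S|^{-1/2}1_S+L^{-5}1_\Lambda,$$
where $S$ runs over the probes of level $n$ and type 2 in $B(0,4KL)$. There are at most $T^C$ of them. Thus $\phi\ge T^{-C}|S|^{-1/2}$ on each, $\phi\ge L^{-6}$ on $\Lambda$, and $\phi\le L^{-5}$ off these probes.

Put $\vartheta_y=\vartheta((\cdot-y)/L)$ for $y\in L\mathbb Z^2$. Consider the multipole moments
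$$\mathfrak m_j=\sum_{|y|\le K_1L}\int\vartheta_y\,(W+m)\,e^{U}\Big(\frac{x_1+ix_2}{K_1^2L}\Big)^jdx,\qquad0\le j<2\gamma.$$
At fixed $U$ they are centered Gaussians. Because the blocks are good, their standard deviations are at most $T^C\lambda L$. Apply Šidák's inequality [18] to their real and imaginary parts. The event that all $|\mathfrak m_j|\le\lambda^2L$ has conditional probability at least $(T^{-C}\lambda)^{4\gamma+2}\ge L^{-C\epsilon}$.

Intersect this event with $\mathcal A_1$, $\mathcal W$ and $\{|t|\le\sqrt{\ln L}\}$. The last two conditions remove conditional probability $O(L^{-1/2})$. The resulting event $\mathcal A$ therefore has $\mathbb P(\mathcal A)\ge L^{-C\epsilon}$.

For real $|E|\le\lambda^2L^{-z}$, $0<\eta\le\lambda^2L^{-z}$ and $\operatorname{Im}g\le0$, define
$$\mathcal B_g=\sqrt\delta\;\phi^{1/2}\big(H+g\sqrt\delta\,\phi-E-i\eta\big)^{-1}\phi^{1/2}.$$

**Lemma 6.** *On $\mathcal A$ we have $\|\mathcal B_0\|>1$.*

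*Proof.* Suppose not. Take $\Phi=\chi(\cdot/L)e_+$, $J=\sqrt\delta\,\phi$ and $\psi=(H-E-i\eta)^{-1}J\xi$. The total source $Q=\int Je^U\chi(\cdot/L)$ satisfies
$$T^{-C}\lambda L\le Q\le T^C\lambda L.\tag{31}$$
The lower bound comes from a positive probe at the origin, and the upper bound from (16).

It follows that
$$\|\phi^{1/2}\psi\|^2\le\|\phi^{1/2}\xi\|^2\le Q/\sqrt\delta\le T^CL^{1+z_2}.$$
By (14), $|\langle u_S,\psi\rangle|\le T^C$ for the probes in $\phi$. Also $\mathcal N\le\lambda^2$, since $\phi\ge L^{-6}$ on $\Lambda$. So (21) gives $a_n\le T^C$ on $B(0,3KL)$. With $F=F_n$, this implies $|F_\pm|\le T^Ce^{\mp h/2}$ there.

Test the upper component of (6) against $\varphi=\theta_L*\chi(\cdot/KL)$. This gives a Gauss law,
$$Q=\int\chi(x/KL)\,(H_0F)_+\,dx+\sum_y\int\varphi\,\vartheta_y\,(Pf)_+\,dx.\tag{32}$$
After integration by parts, the first term involves only $F_-$ at $|x|\asymp KL$. By (30) it is at most $T^C\lambda^2L$.

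Each of the $O(K^2)$ terms of the sum is $e^{h(y)/2}$ times its value in the local gauge. We make three simplifications.

- Replacing $f$ by $F$ costs $T^C\lambda^2L$, by (18).
- Dropping the energy from $P$ costs $T^C\lambda^2L$, by Lemma 3.
- Dropping the terms with $|y|>K_1L$ costs $T^C\lambda K_1^{-\gamma/2}L=T^C\lambda^{5/4}L$, by (16).

What remains is
$$\sum_{|y|\le K_1L}\int\vartheta_y\,(W+m)\,e^UF_+\,dx.\tag{33}$$

On $B(0,2K_1^2L)$ we have $e^{-h/2}\le T^C\lambda^{-1/2}$, so $|F_+|\le T^C\lambda^{-1/2}$. Moreover $2i\bar\partial F_+=\theta_L*\varrho_-$. By (18), this function and its derivatives at scale $L$ are at most $T^C\lambda^{1/2}/L$.

Subtract from $F_+$ the Cauchy transform of $\chi(\cdot/2K_1^2L)\,\bar\partial F_+$, which has norm $\|\cdot\|_L\le T^C\lambda^{1/2}$. The difference is holomorphic in $B(0,K_1^2L)$ and bounded by $T^C\lambda^{-1/2}$. Keep its Taylor terms of degree less than $2\gamma$. On $B(0,2K_1L)$ the error in $\|\cdot\|_L$ is at most
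$$T^C\lambda^{-1/2}K_1^{-2\gamma}=T^C\lambda^{1/2}.$$
By (16), the two errors contribute at most $T^C\lambda^{3/2}L$ to (33). The polynomial contributes at most $T^C\lambda^{-1/2}\sum_j|\mathfrak m_j|\le T^C\lambda^{3/2}L$.

Altogether $Q\le T^C\lambda^{5/4}L$, which contradicts (31). ∎

*Spectral weight at $E$.* The resolvent identity reads $\mathcal B_0=\mathcal B_g+g\mathcal B_g\mathcal B_0$. With Lemma 6 it gives $\|\mathcal B_{-i}\|>1/2$. Hence some unit vector $v$ has $|\langle v,\mathcal B_{-i}v\rangle|\ge1/4$.

The function $g\mapsto\langle v,\mathcal B_{-g}v\rangle$ is analytic in the upper half plane and continuous up to the real axis. It has nonnegative imaginary part and modulus at most $1/\operatorname{Im}g$. It is therefore the Stieltjes transform of a measure of mass at most one, with density $\pi^{-1}\langle v,\operatorname{Im}\mathcal B_{-g}v\rangle$. Evaluation at $g=i$ shows that $[-8,8]$ carries mass at least $1/4-1/8$. That is,
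$$\frac1\pi\int_{-8}^8\langle v,\operatorname{Im}\mathcal B_g\,v\rangle\,dg\ge\frac18.\tag{34}$$

We next convert the weight $\phi$ into the uniform weight. Lemmas 3–5 apply to $H_g=H+g\sqrt\delta\,\phi$ for all real $|g|\le8$. By (13) and (16), each probe in $\phi$ satisfies $\int_S\phi\,\omega_n\le T^CL^{1+z_2}$. Use (20), and then (21) with probes of type 1. Every homogeneous solution for $H_g$ with energy in $I_0$ obeys
$$\|\phi^{1/2}\psi\|^2\le\langle\psi,\Theta\psi\rangle,\qquad\Theta=T^CL^{z_2-z}1_{B(0,5KL)}+2L^{-5}1_\Lambda.$$
The function $\Theta$ is deterministic.

Let $\mathcal P_\eta$ be the normalized Lorentzian of width $\eta$ centered at $E$, restricted to $I_0$. Energies outside $I_0$ contribute to (34) an amount that tends to zero with $\eta$, uniformly in the sample. So for small $\eta$, (F2) gives on $\mathcal A$
$$\frac1{16}\le\sqrt\delta\int_{-8}^8\operatorname{Tr}\big[\Theta^{1/2}\mathcal P_\eta(H_g)\Theta^{1/2}\big]\,dg.$$

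Multiply by $1_{\mathcal A}$ and take the expectation. At fixed $U$, undo the shift $w\to w+g\phi$. On $\mathcal A$ this changes the Gaussian density by a factor at most $e^{8\sqrt{\ln L}+32}\le T$. We obtain
$$L^{-C\epsilon}\le T^C\sqrt\delta\,L^{2+z_2-z}\int\mathcal P_\eta\,d\nu\le T^CL^{2-z}\int\mathcal P_\eta\,d\nu.$$
Letting $\eta\to0$ at a Lebesgue point of $\rho$ proves (29).

*Proof of Theorem (a).* Take the largest $L=M^n$ with $\lambda_W\le\lambda$. Then $\lambda_W\gtrsim\lambda$ and $L\asymp\delta^{-1/(z'+2\epsilon^2)}$. Since $z\ge z_2$, we have $E_\delta\le\lambda L^{-z}$. For small $\epsilon$ we also have $\delta^\kappa E_\delta\le\lambda^2L^{-z}$.

Equation (24) with $b=2$ gives $\rho\le T^C\lambda^{-1}L^{z-2}$ almost everywhere on $I_0$, and (29) gives the lower bound. Finally, $L^{z-2}$ lies between $\delta^{\alpha+C\epsilon}$ and $\delta^{\alpha-C\epsilon}$. Choosing $\epsilon$ small in terms of $\kappa$ proves (3). ∎

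### C. Crossover to the random vector potential fixed line

One more estimate is needed. If $\lambda_W\le\lambda^2$, then
$$\nu(I_1)\gtrsim\lambda^6L^{-2},\qquad I_1=[-2\lambda^{-1}L^{-z},\,2\lambda^{-1}L^{-z}].\tag{35}$$
With probability at least $1/2$, the event $\mathcal G$ for the cell at the origin holds and all blocks centered in $B(0,10N'L)$ are good. Work on this event, in the gauge $U_{L,\infty}(0)=0$. Take
$$\Phi=\chi(\cdot/L)e_+,\qquad J=\lambda L^{-z},\qquad E=i\lambda^2L^{-z},\qquad\psi=(H-E)^{-1}J\xi.$$
Then (31) holds again, now by a probe of type 1. In particular $\|\xi\|^2\le Q/J\le T^CL^{1+z}$.

Suppose $\|\psi\|\le\lambda^2\|\xi\|$. By (14) and (21), $a_n\le T^C$ on $B(0,6N'L)$. On the annulus $2N'L\le|x|\le4N'L$ the source does not enter (21), so $a_n\le T^C\lambda^2$ there. Apply (32) with $K=4N'$. Since $\lambda_E,\lambda_W\le\lambda^2$, Lemma 3 and (18) give $Q\le T^C\lambda^2L$. This contradicts (31).

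Hence $\|(H-E)^{-1}\xi\|\ge\lambda L^z\|\xi\|$. On the other hand, the spectral theorem gives
$$\|(H-E)^{-1}\xi\|^2\le\lambda^{-4}L^{2z}\|\Pi_{I_1}\xi\|^2+\tfrac14\lambda^2L^{2z}\|\xi\|^2.$$
So $\|\Pi_{I_1}\xi\|^2\ge\frac34\lambda^6\|\xi\|^2$. As $\xi$ is supported in $B(0,L)$, the trace of $\Pi_{I_1}$ over that ball is at least $\frac34\lambda^6$. This proves (35).

*Proof of Theorem (b).* For $E\le E_\delta$ the claim follows from (a), because $E_\delta^{2/z-1}=\delta^\alpha$. For the lower bound one restricts to $[-\delta^\kappa E,\delta^\kappa E]$.

Let $E>E_\delta$, and note that $\lambda_W=(E_\delta L^z)^{z_2/z}$. With $L\asymp E^{-1/z+\epsilon}$, both couplings are at most $\lambda$. Then (24) with $b=1$ gives $\nu([-E,E])\le E^{2/z-C\epsilon}$.

If $E_\delta\le E^{1+2z\epsilon}$, take instead $L\asymp E^{-1/z-\epsilon}$. Then $\lambda_W\le\lambda^2$ and $I_1\subset[-E,E]$, so (35) gives $\nu([-E,E])\ge E^{2/z+C\epsilon}$. In the remaining range the same bound follows from $\nu([-E,E])\ge\nu([-E_\delta,E_\delta])$ and (a). As $\epsilon$ is arbitrary, (4) follows. ∎

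## V. Conclusion

We have proved that weak scalar disorder, with or without a random mass of no greater strength, cuts off the power law of the random gauge model at the energy $\delta^{z/z'}$. Below that energy the DOS is $\delta^{\alpha+o(1)}$, with
$$\alpha=\begin{cases}\dfrac{1-\sigma}{4\sigma},&0<\sigma\le\frac12,\\[2mm]\dfrac{1-\sigma}{2(\sqrt{8\sigma}-1)},&\frac12\le\sigma\le2,\\[2mm]\dfrac{3-\sqrt{8\sigma}}{2(\sqrt{8\sigma}-1)},&\sigma\ge2.\end{cases}$$
Both transitions predicted in [4] therefore occur, and the variational exponents are exact. The transition at $\sigma=2$ is the freezing of $\int e^{U}$, which couples to the energy. The one at $\sigma=1/2$ is the freezing of $\int e^{2U}$, which sets the variance of a matrix element of $W$. In the proof, these are the values at which the probes of types 1 and 2 reach the highest points of the field. Since $\alpha>-1/2$, the upper bound improves on Wegner's by a power of $\delta$ for every $\sigma$.

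The theorem identifies exponents only. It does not give the logarithmic factors and scaling functions proposed in [4,6]. Above $E_\delta$ it controls the integrated DOS rather than the pointwise one. It does not cover a random mass much stronger than the scalar potential. Finally, because the argument avoids the strongly coupled regime at long distances, it says nothing about transport or the localization exponent of the QH transition.
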